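\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\rk}{rk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Exam}[Def]{Example}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Pro}[Def]{Proposition}
\title[The Irrationality of Complete Intersections]{On the Irrationality of Complete Intersections in Arbitrary Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a bounded error, the degree of irrationality and the covering gonality of a general complete intersection of large multidegree in any smooth complex projective variety. The codimension is arbitrary, the equations may come from different ample line bundles, and there is no condition on the ratios of the degrees. The main step is an extension theorem: every dominant map to a projective space of the same dimension, whose degree is at most a constant times the product of the degrees, comes from the ambient variety.
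\end{abstract}
\maketitle

\section{Introduction}
The gonality of a curve has two standard generalizations to a complex projective variety $Z$ of dimension $n$, see \cite{BDELU17}. The \emph{degree of irrationality} $\irr(Z)$ is the least degree of a dominant rational map $Z\dashrightarrow\PP^n$. The \emph{covering gonality} $\cg(Z)$ is the least gonality of the general member of a family of curves covering $Z$. By a theorem of Max Noether, the gonality of a smooth plane curve is computed by a projection of the plane. This suggests the following problem. If $Z$ is cut out by sufficiently ample divisors in a fixed variety $X$, do its maps of low degree come from $X$, and which invariants of $X$ determine $\irr(Z)$ and $\cg(Z)$? For the degree of irrationality of a single divisor this was answered by Levinson--Stapleton--Ullery \cite{LSU23}. We answer it for general complete intersections of any codimension.

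Let $X$ be a smooth complex projective variety of dimension $N=n+r$ with $n,r\ge1$, and let $L_1,\dots,L_r$ be ample line bundles on $X$. For any $r$-cycle $W$ on $X$ we put
$$\ell(W)=L_1\cdot\ldots\cdot L_r\cdot W.$$
The answer is given in terms of two positive integers.

\begin{Def}
\begin{enumerate}
\item[(i)] Let $\mu$ be the minimum of $\ell(W)$, where $W$ is the closure of the general fiber of a dominant rational map $X\dashrightarrow\PP^n$.
\item[(ii)] A \emph{pencil} is an irreducible closed subvariety $V\subseteq X\times\PP^1$ of dimension $r+1$ which dominates $\PP^1$ and is generically finite over its image in $X$. Its \emph{degree} is $\ell(V_t)$ for a general $t\in\PP^1$. Let $\gamma$ be the least degree of an algebraic family of pencils whose total space dominates $X$.
\end{enumerate}
\end{Def}

For $r=1$ the number $\mu$ is a minimal fibering degree as introduced in \cite{LSU23}. Taking preimages of lines shows that $\gamma\le\mu$. By a complete intersection of type $(d_1,\dots,d_r)$ we mean a smooth $n$-dimensional variety $Z$ which is the scheme-theoretic intersection of divisors in $|d_1L_1|,\dots,|d_rL_r|$. We always write
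$$D=d_1\cdots d_r.$$
Our first result describes all maps from $Z$ to $\PP^n$ whose degree has the order of magnitude of $D$.

\begin{Thm}\label{thm_extension}
For every $\lambda>0$ there are constants $d_0$ and $B_0$, depending only on $X$, $L_1,\dots,L_r$ and $\lambda$, with the following property. Let $d_1,\dots,d_r\ge d_0$ and let $Z$ be a general complete intersection of type $(d_1,\dots,d_r)$. Then every dominant rational map $f\colon Z\dashrightarrow\PP^n$ with $\deg f\le\lambda D$ is the restriction of a rational map $\varphi\colon X\dashrightarrow\PP^n$, such that the closure $W$ of the general fiber of $\varphi$ satisfies
$$\ell(W)D-B_0\le\deg f\le\ell(W)D.$$
\end{Thm}

This gives the first of the following two formulas.

\begin{Thm}\label{thm_main}
There are constants $d_0$ and $B_0$, depending only on $X$ and $L_1,\dots,L_r$, such that for all $d_1,\dots,d_r\ge d_0$ a general complete intersection $Z$ of type $(d_1,\dots,d_r)$ satisfies
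$$\mu D-B_0\le\irr(Z)\le\mu D,\qquad \gamma D-B_0\le\cg(Z)\le\gamma D.$$
\end{Thm}

Plane curves show that the error term cannot be omitted. Our proof does not give explicit values for $d_0$ and $B_0$. Here are two cases in which $\mu$ and $\gamma$ are easy to compute.

\begin{Exam}
\begin{enumerate}
\item[(i)] Let $n=1$. Then $\mu$ is the least value of $\ell(M)$ for a divisor $M$ with $h^0(X,M)\ge2$, and every map computing the gonality of the curve $Z$ extends to $X$. For instance, let $(X,\Theta)$ be a principally polarized abelian variety of Picard number one and $L_i=\Theta$ for all $i$. Then $\gon(Z)=2\cdot N!\cdot D-O(1)$.
\item[(ii)] Let $X$ be a smooth complete intersection of degree $e$ in a projective space, let $L_i=\OO_X(1)$, and assume $r>n$. By the Lefschetz theorem, $\ell(W)$ is always divisible by $e$. A linear projection then shows that $\mu=\gamma=e$.
\end{enumerate}
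\end{Exam}

Let us compare these theorems with earlier work. Extension theorems for pencils on a divisor go back to Serrano \cite{Ser87}. Hypersurfaces in projective space were treated in \cite{BCD14,BDELU17}, and hypersurfaces in several Fano varieties by Stapleton--Ullery \cite{SU20}. In higher codimension the focus has been on $X=\PP^N$. For curves there are the bound of Lazarsfeld \cite{Laz97} and the description of pencils of low degree by Hotchkiss--Lau--Ullery \cite{HLU20}. It was asked in \cite{BDELU17} whether there are multiplicative bounds in every dimension. After partial results of Chen \cite{Che21}, Chen--Church--Zhao \cite{CCZ24} proved by degeneration that $\cg(Z)\ge(1-\epsilon)D$ for general complete intersections of large degrees in $\PP^N$. The closest work to ours is \cite{LSU23}. There it is shown that the maps computing the degree of irrationality of a divisor of large degree extend to the ambient variety, and this is applied to complete intersections with sufficiently unbalanced degrees. To our knowledge, neither the extension property nor the leading constants were known for arbitrary $X$ and $r\ge2$ when the degrees are comparable.

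The proof has two parts. First, we consider a curve $C$ moving in $Z$ together with a map $C\to\PP^1$, and we construct equations for its graph in $X\times\PP^1$. The positivity of the normal bundle of $Z$ limits the number of independent equations of low degree. This forces the fibers of $C\to\PP^1$ to lie on $r$-dimensional varieties $W$ of bounded degree. The construction follows the pattern of Siegel's lemma and of zero estimates in transcendence theory \cite{Phi86}. For space curves, a connection between the gonality and the positivity of the embedding was found by Paoletti \cite{Pao94}. Second, we use the Cayley--Bacharach property, as in \cite{BCD14,BDELU17,LSU23}, to show that a fiber fills almost all of $W\cap Z$.

\section{Hilbert Functions and Moving Curves}\label{sec_prelim}
This section fixes the notation and provides the tools for the proof. We write line bundles additively. We fix a very ample line bundle $H$ such that
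\begin{itemize}
\item the associated embedding $X\subseteq\PP^M$ is projectively normal and cut out by quadrics,
\item $H^j(X,kH)=0$ for all $j,k\ge1$, and
\item $T_X(H)$ and $H-K_X$ are globally generated.
\end{itemize}
Every sufficiently large multiple of an ample line bundle has these properties. Degrees of subvarieties refer to $H$. We also fix an integer $a\ge1$ such that $aL_i-H$ is nef for all $i$. Then $\deg W\le a^r\ell(W)$ for every effective $r$-cycle $W$. After renumbering we may assume $d_1\le\dots\le d_r$. Constants depend only on $X$, $H$, the $L_i$ and the parameters named in the statement at hand. We say that $d_1$ is \emph{large} if it exceeds such a constant.

We need the following standard facts about the multiplier ideals of a non-zero ideal sheaf $\mathfrak a$ on a smooth projective variety $Y$, see \cite[Chapter 9]{Laz04}. Let $A$ be very ample, let $\mathfrak a(eA)$ be globally generated, and let $k>\alpha e$ be an integer. Then Nadel's theorem gives
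$$H^j(Y,\mathcal J(\mathfrak a^\alpha)(K_Y+kA))=0\qquad\text{for all }j>0,$$
and $\mathcal J(\mathfrak a^\alpha)(K_Y+(k+\dim Y)A)$ is globally generated. Let $V$ be an irreducible component of the zero set of $\mathfrak a$ of codimension $c$. Then the log canonical threshold $\alpha$ of $\mathfrak a$ at the generic point of $V$ is at most $c$. For this $\alpha$ the ideal $\mathcal J(\mathfrak a^\alpha)$ is non-trivial and radical at that point, so it coincides there with the ideal of $V$.

We denote by $h_W$ the Hilbert function of a reduced subscheme $W\subseteq\PP^M$. The lower bound in the next lemma is due to Chardin--Philippon \cite{CP99}. We include a short proof.

\begin{Lem}\label{lem_hilbert}
Let $W\subseteq\PP^M$ be reduced and of pure dimension $s$.
\begin{enumerate}
\item[(i)] We have $h_W(k)\le(s+1)k^s\deg W$ for all $k\ge1$.
\item[(ii)] If $W$ is a union of irreducible components of the zero set of some forms of degree at most $e$, then $h_W(k)\ge e^s\deg W$ for all $k\ge Me$.
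\end{enumerate}
\end{Lem}
\begin{proof}
For (i) we may assume that $W$ is irreducible. Its $k$-th Veronese image has degree $k^s\deg W$ and spans a projective space of dimension $h_W(k)-1$. Hence $h_W(k)\le k^s\deg W+s$.

For (ii) put $c=M-s$ and let $W_j$ be a general linear section of $W$ of dimension $j$. The $\deg W$ points of $W_0\subseteq\PP^c$ are isolated zeros of an ideal $\mathfrak a$ generated in degree $e$. If $c\ge1$, they are therefore isolated zeros of $\mathcal J(\mathfrak a^c)$, and Nadel's theorem gives $h_{W_0}(k)=\deg W$ for $k\ge ce$. For $c=0$ this is trivial. Since $h_{W_j}(k)-h_{W_j}(k-1)\ge h_{W_{j-1}}(k)$, we get
$$h_W(k)\ge\binom{k-ce+s}{s}\deg W.$$
For $k\ge Me$ we have $k-ce\ge se$, so the binomial coefficient is at least $e^s$.
\end{proof}

A \emph{moving curve} in $Z$ is a non-constant morphism $\nu\colon C\to Z$ from a smooth irreducible projective curve, such that the normal sheaf
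$$\mathcal N=\nu^*T_Z/T_C$$
is generically generated by its global sections. The general member of a covering family of curves is moving. Indeed, its normal bundle in the total space of the family is trivial and maps generically onto $\mathcal N$.

For a morphism $u\colon C\to\PP^1$ of degree $\delta\ge1$ we write $\widetilde C\subseteq X\times\PP^1$ for the image of $(\nu,u)$, and we put $\Gamma_t=\nu(u^{-1}(t))$. If $\nu$ is birational onto its image, then $\#\Gamma_t=\delta$ for general $t$. These sets have the following well-known Cayley--Bacharach property, compare \cite{BCD14}.

\begin{Lem}\label{lem_trace}
Let $\nu\colon C\to Z$ be a moving curve which is birational onto its image, and let $t$ be general. Then there are non-zero linear forms $\theta_x$ on the fibers of $K_Z$ at the points $x\in\Gamma_t$, such that $\sum_{x\in\Gamma_t}\theta_x(\omega(x))=0$ for all $\omega\in H^0(Z,K_Z)$.
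\end{Lem}
\begin{proof}
Contraction with $n-1$ generically independent sections of $\mathcal N$ defines a non-zero map $\nu^*K_Z\to K_C$. The trace along $u$ of the image of $\omega$ is a holomorphic $1$-form on $\PP^1$, hence zero. Its value at a general $t$ gives the relation.
\end{proof}

\section{Varieties of Bounded Degree through the Fibers}\label{sec_bounded}
We now carry out the first part of the proof. In this section $Z$ need not be general.

\begin{Pro}\label{pro_bounded}
For every $\kappa\ge1$ there is a constant $c_\kappa$ such that the following holds for large $d_1$. Let $\nu\colon C\to Z$ be a moving curve and let $u\colon C\to\PP^1$ have degree $\delta\le\kappa\deg\nu^*H$. Then $\widetilde C$ lies on an irreducible subvariety $V\subseteq X\times\PP^1$ whose general fiber $V_t$ has dimension $s\ge r$ and satisfies
$$d_1^{\,s-r}\deg V_t\le c_\kappa\,\delta/D.$$
\end{Pro}

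Put $Y=X\times\PP^1$ and let $F$ be the class of a fiber of $Y\to\PP^1$. We work with the very ample line bundle
$$A=H+bF,\qquad b=\lceil(\deg\nu^*H)/\delta\rceil.$$
Its pullback $A_C$ to $C$ satisfies
\begin{align}\label{equ_degree}
\deg A_C\le(\kappa+2)\deg\nu^*H.
\end{align}
The bundles $T_Y(A)$ and $A-K_Y$ are globally generated. Let $I_k\subseteq H^0(Y,kA)$ be the space of sections vanishing on $\widetilde C$, and let $\Bs(I_k)$ be its zero set. These sets contain $\widetilde C$ and decrease with $k$. We write $\rho(k)=h_{\Gamma_t}(k)$ for general $t$. The function $\rho$ is non-decreasing and bounded by $\delta$.

\begin{Lem}\label{lem_siegel}
If $V\subseteq\Bs(I_k)$, then $h_{V_t}(k)\le2\rho(k)$ for general $t$.
\end{Lem}
\begin{proof}
Let $\mathcal K$ and $\mathcal E$ be the kernel and the image of the evaluation map
$$H^0(X,kH)\otimes\OO_{\PP^1}\to u_*\nu^*\OO_X(kH).$$
Then $\mathcal E$ is a vector bundle of rank $\rho(k)$. A summand $\OO(j)$ of $\mathcal E$ gives a non-zero section of $\nu^*\OO_X(kH)\otimes u^*\OO(-j)$. Thus $j\delta\le k\deg\nu^*H$, and so $j\le kb$. Writing $\mathcal K=\bigoplus_i\OO(-b_i)$, we obtain $b_i\ge0$ and $\sum_i b_i=\deg\mathcal E\le kb\rho(k)$. Hence at most $\rho(k)$ of the $b_i$ exceed $kb$.

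The remaining summands form a subbundle $\mathcal K'$ of the trivial bundle of corank at most $2\rho(k)$. The bundle $\mathcal K'(kb)$ is generated by its global sections, and these belong to $I_k$. Therefore the fiber $\mathcal K'_t\subseteq H^0(X,kH)$ consists of forms vanishing on $V_t$.
\end{proof}

We set $q=\max\{M,N(2N+5)\}$.

\begin{Lem}\label{lem_normal}
Let $V\supseteq\widetilde C$ be an irreducible component of $\Bs(I_e)$ which is contained in $\Bs(I_{qe})$. If $aN(\kappa+2)qe<d_i$, then $\dim V_t\ge r-i+1$.
\end{Lem}
\begin{proof}
Let $c=N-\dim V_t$ be the codimension of $V$ in $Y$. We have to show $c<n+i$, and we may assume $c\ge1$.

We first construct $c$ equations with independent differentials along $\widetilde C$. Let $\mathfrak a$ be the base ideal of $I_e$ and let $\alpha\le N$ be its log canonical threshold at the generic point of $V$. For $k=Ne+N+3$ the sheaf $\mathcal J(\mathfrak a^\alpha)(kA)$ is globally generated. So there are $s_1,\dots,s_c\in H^0(Y,kA)$ which vanish on $V$ and have independent differentials at its generic point. Choose $\xi_1,\dots,\xi_c\in H^0(Y,T_Y(A))$ with $\det(ds_j(\xi_l))\ne0$ on $V$, and choose $\sigma\in H^0(Y,A)$ not vanishing identically on $\widetilde C$. The expression $\sigma^{k+1}\xi_l(s_j/\sigma^k)$ is a global section of $(k+2)A$, which restricts to $\sigma\,ds_j(\xi_l)$ on $V$. The determinant of these sections is a section of $c(k+2)A$ which is non-zero on $V$. As $c(k+2)\le qe$ and $V\subseteq\Bs(I_{qe})$, it cannot vanish identically on $\widetilde C$. Hence the map
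$$(ds_1,\dots,ds_c)\colon\ \nu^*T_X\oplus u^*T_{\PP^1}\to\OO_C(kA_C)^{\oplus c}$$
is generically surjective. It vanishes on $T_C$.

Let $Q$ be the quotient of the target by the saturation of the image of $u^*T_{\PP^1}$. Since $\deg u^*T_{\PP^1}>0$, we have
$$\rk Q\ge c-1,\qquad\deg Q\le ck\deg A_C.$$
The induced map $\nu^*T_X\to Q$ is generically surjective and vanishes on $T_C\subseteq\nu^*T_X$. Let $Q'\subseteq Q$ be the saturation of the image of $\mathcal N$. It has rank at most $n-1$. It is generically generated by global sections, so $\deg Q'\ge0$. By (\ref{equ_degree}), the bundle $Q''=Q/Q'$ therefore satisfies
$$\rk Q''\ge c-n,\qquad\deg Q''\le Nqe(\kappa+2)\deg\nu^*H<\tfrac{d_i}{a}\deg\nu^*H.$$
On the other hand, the pullback $\bigoplus_j\nu^*\OO_X(d_jL_j)$ of the normal bundle of $Z$ maps generically onto $Q''$. Hence a sum of $\rk Q''$ of its summands injects into $Q''$. If $c\ge n+i$, one of these summands has an index $j\ge i$. All summands have positive degree, so $\deg Q''\ge d_j\deg\nu^*L_j\ge\frac{d_i}{a}\deg\nu^*H$. This is a contradiction.
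\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_bounded}]
Fix $1\le i\le r$ and put
$$e_0=\left\lfloor\frac{d_i}{2aN(\kappa+2)q^{N+1}}\right\rfloor,\qquad e_j=q^je_0\quad(0\le j\le N+1).$$
As $d_1$ is large, we have $e_0\ge2$. Starting with $j=N+1$, we choose irreducible components $V^{(j)}$ of $\Bs(I_{e_j})$ such that
$$\widetilde C\subseteq V^{(N+1)}\subseteq\dots\subseteq V^{(0)}.$$
These $N+2$ varieties have dimensions between $1$ and $N+1$. Thus $V^{(j)}=V^{(j+1)}$ for some $j\le N$. Put $V=V^{(j)}$, $e=e_j$ and $s=\dim V_t$. Lemma \ref{lem_normal} gives $s\ge r-i+1$.

For general $t$, the fiber $V_t$ is reduced of pure dimension $s$, and it is a union of components of a set cut out in $\PP^M$ by forms of degree at most $e$. Lemmas \ref{lem_hilbert}(ii) and \ref{lem_siegel} yield
$$e^s\deg V_t\le h_{V_t}(qe)\le2\rho(qe)\le2\rho(d_i).$$
The quotient $d_i/e$ is bounded by a constant. Hence there is a constant $c'\ge1$ with
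\begin{align}\label{equ_scale}
d_i^{\,s}\deg V_t\le c'\rho(d_i).
\end{align}
Since $\Gamma_t\subseteq V_t$, Lemma \ref{lem_hilbert}(i) shows for $i\ge2$ that
$$\rho(d_{i-1})\le(N+1)d_{i-1}^{\,s}\deg V_t\le(N+1)c'\rho(d_i)\left(\frac{d_{i-1}}{d_i}\right)^{r-i+1}.$$
We combine these inequalities for $i=2,\dots,r$ with $\rho(d_r)\le\delta$ and obtain
$$\rho(d_1)\le((N+1)c')^{r-1}\,\delta\,d_1^{\,r}/D.$$
By (\ref{equ_scale}), the variety $V$ constructed for $i=1$ has the required properties.
\end{proof}

\begin{Cor}\label{cor_bounded}
\begin{enumerate}
\item[(i)] For large $d_1$, every moving curve satisfies $\gon(C)\ge D/c_1$. In particular $\cg(Z)\ge D/c_1$.
\item[(ii)] For every $\lambda>0$ there is an integer $m$ such that the following holds for large $d_1$. If $\nu\colon C\to Z$ is moving and $\deg u\le\lambda D$, then $\widetilde C$ lies on an irreducible subvariety $V\subseteq X\times\PP^1$ of dimension $r+1$ with $\deg V_t\le m$.
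\end{enumerate}
\end{Cor}
\begin{proof}
We have $\gon(C)\le\deg\nu^*H$. So (i) follows from Proposition \ref{pro_bounded} with $\kappa=1$, applied to a map $u$ of least degree. It also follows that $\deg\nu^*H\ge D/c_1$. In (ii) we may therefore take $\kappa=\max\{1,c_1\lambda\}$, and we get $d_1^{\,s-r}\deg V_t\le c_\kappa\lambda$. For $d_1>c_\kappa\lambda$ this forces $s=r$.
\end{proof}

\section{The Residual Intersection}\label{sec_residual}
Our next goal is to show that $\Gamma_t$ contains all but boundedly many points of $V_t\cap Z$. Here we use that $Z$ is general. The jet argument in the following lemma is a version of Tougeron's theorem that finite multiplicity holds outside a set of infinite codimension \cite{Tou72}.

\begin{Lem}\label{lem_general}
For every $m'$ there is a constant $B$ such that the following holds if $d_1$ is large and $Z$ is general. Let $W\subseteq X$ be any reduced subscheme of pure dimension $s\le r$ and of degree at most $m'$.
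\begin{enumerate}
\item[(i)] If $s<r$, then $\#(W\cap Z)\le B$.
\item[(ii)] If $s=r$, then $W\cap Z$ is finite. At all but at most $B$ of its points, $W$ is smooth and transversal to $Z$. Moreover,
$$\ell(W)D-B\le\#(W\cap Z)\le\ell(W)D.$$
\end{enumerate}
\end{Lem}
\begin{proof}
The subschemes $W$ are the fibers of finitely many families, so it suffices to treat one family $\mathcal W\to T$. For large $d_1$, each $d_iL_i$ separates jets of any fixed order at any fixed number of points. Put $\Lambda=\bigoplus_iH^0(X,d_iL_i)$.

Let $k=\dim T+1$. The $k$-tuples of distinct points in a common fiber of $\mathcal W\to T$ form a variety of dimension at most $\dim T+ks$. Passing through such a tuple imposes $kr$ conditions on $\Lambda$. For $s<r$ a general $Z$ therefore contains no such tuple, which proves (i).

Now let $s=r$. The same count bounds the number of points of $Z$ on the singular locus of $W$. A non-transversal intersection at $k$ given smooth points of $W$ is a condition of codimension $k(r+1)>\dim T+kr$. So the number of such points is bounded as well. It remains to bound the length of $\OO_{W\cap Z,x}$ uniformly in $W$ and $x$. This suffices, since the intersection multiplicities are at most these lengths \cite[Proposition 7.1]{Ful98} and add up to $\ell(W)D$.

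For any $k\ge 0$ let $J_k\to\mathcal W$ be the vector bundle with fiber $(\OO_{X,x}/\mathfrak m_x^{k+1})^r$ at $(W,x)$. Let $\Sigma_k\subseteq J_k$ be the closed set defined by
$$\operatorname{length}\OO_{W,x}/(f_1,\dots,f_r,\mathfrak m_x^{k+1})>k.$$
By Nakayama's lemma, a tuple of germs has its $k$-jet outside $\Sigma_k$ if and only if it generates an ideal of colength at most $k$ in $\OO_{W,x}$. In particular, for $k'\ge k$ the set $\Sigma_{k'}$ lies in the preimage of $\Sigma_k$.

Every $k$-jet is represented by a tuple of finite colength. Indeed, if $y_1,\dots,y_r$ is a system of parameters of $\OO_{W,x}$, then the ideal $(\epsilon f_i+y_i^{k+1})_i$ has finite colength for $\epsilon=0$, hence for general $\epsilon$. Thus, for some $k'>k$, no irreducible component of the preimage of $\Sigma_k$ is contained in $\Sigma_{k'}$. Repeating this step, we find a $k$ with $\dim\Sigma_k<\rk J_k$. After trivializing the $L_i$ locally, the evaluation $\mathcal W\times\Lambda\to J_k$ is a surjection of vector bundles. The preimage of $\Sigma_k$ has dimension less than $\dim\Lambda$, so a general element of $\Lambda$ gives length at most $k$ for all $(W,x)$.
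\end{proof}

For the rest of this section we fix $\lambda>0$ and take $m$ from Corollary \ref{cor_bounded}(ii). We let $B$ be the constant of Lemma \ref{lem_general} for
$$m'=\max\{m^n\deg X,\ m(nm+1)\}.$$
The proof of the next proposition uses the converse of the residue theorem in the manner of Griffiths--Harris \cite{GH78}.

\begin{Pro}\label{pro_residual}
Let $d_1$ be large and $Z$ general. Let $\nu\colon C\to Z$ be a moving curve which is birational onto its image, and let $u\colon C\to\PP^1$ have degree $\delta\le\lambda D$. Then $\widetilde C$ lies on a pencil $V$, such that for general $t$ the fiber $W=V_t$ has the following properties.
\begin{enumerate}
\item[(i)] We have $\deg W\le m$, and every irreducible component of $W$ contains more than $B$ points of $\Gamma_t$.
\item[(ii)] At most $B$ points of $W\cap Z$ lie outside $\Gamma_t$.
\item[(iii)] We have $\ell(W)D-2B\le\delta\le\ell(W)D$.
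\end{enumerate}
\end{Pro}
\begin{proof}
Take $V$ from Corollary \ref{cor_bounded}(ii). If $V$ were not a pencil, it would be of the form $W\times\PP^1$. Then $W\cap Z$ would contain $\nu(C)$, contrary to Lemma \ref{lem_general}. Since $V$ is irreducible, the monodromy permutes the components of $W=V_t$ transitively, and it preserves $\Gamma_t$. So each component contains at least $\delta/m\ge D/(c_1m)$ points of $\Gamma_t$. This proves (i) for large $d_1$. Part (iii) follows from (ii) and Lemma \ref{lem_general}(ii).

We turn to (ii). The forms of degree $m$ vanishing on $W$ cut out $W$ as a set, and they generate its ideal at its smooth points. This is seen by taking cones over $W$, see \cite{Mum70}. Hence $n$ general such forms define a subscheme $W'\subseteq X$ of pure dimension $r$, which contains $W$ and agrees with $W$ near those points of $\Gamma_t$ where $W$ is smooth. By Lemma \ref{lem_general} the scheme $S=W'\cap Z$ is finite. It is the zero scheme of a section of the bundle
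$$E=\OO_X(mH)^{\oplus n}\oplus\bigoplus_{i=1}^r\OO_X(d_iL_i)$$
of rank $N$. We put
$$P=K_X+\sum_{i=1}^rd_iL_i-H,\qquad G=K_X+\det E-P=(nm+1)H.$$
Note that $(P+H)|_Z=K_Z$. Multiplying by a linear form without zeros on $\Gamma_t$, we obtain from Lemma \ref{lem_trace} a functional $\theta$ on $H^0(S,P|_S)$ which vanishes on the image of $H^0(X,P)$. Its component at a point $x\in S$ is non-zero if and only if $x\in\Gamma_t$.

Serre duality and the Koszul resolution of $\OO_S$ give isomorphisms
$$H^0(S,P|_S)^\vee\cong\operatorname{Ext}^N_X(P|_S,K_X)\cong H^0(S,G|_S),$$
which respect the decomposition over the points of $S$. The Koszul complex is self-dual. Therefore the transpose of the restriction map $H^0(X,P)\to H^0(S,P|_S)$ is, up to sign, the composition
$$H^0(S,G|_S)\to H^1(X,\mathcal I_S(G))\to H^N(X,\Lambda^NE^\vee(G))$$
of the connecting maps of the Koszul complex twisted by $G$. The second arrow is injective, because $H^j(X,\Lambda^jE^\vee(G))=0$ for $1\le j\le N-1$. To see this, note that the summands of $\Lambda^jE^\vee(G)$ have the form $kH-\sum_{i\in I}d_iL_i$ with $1\le k\le nm+1$. For $I=\emptyset$ we use the choice of $H$. For $I\ne\emptyset$ we use Kodaira vanishing, as $d_1$ is large.

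It follows that $\theta$ corresponds to the restriction of a section $g\in H^0(X,G)$. This section vanishes at every point of $S\setminus\Gamma_t$, and it does not vanish at the reduced points of $S$ in $\Gamma_t$. By (i) and Lemma \ref{lem_general}(ii), every component of $W$ contains such a reduced point. Thus $W\cap\{g=0\}$ has pure dimension $r-1$ and degree at most $m'$. It contains $(W\cap Z)\setminus\Gamma_t$, so Lemma \ref{lem_general}(i) gives (ii).
\end{proof}

\section{The Covering Gonality}
We can now establish the second formula of Theorem \ref{thm_main}.

For the upper bound, let $\mathcal V\subseteq T\times X\times\PP^1$ be an irreducible family of pencils of degree $\gamma$ which dominates $X$. The locus where $\mathcal V\to T\times X$ is quasi-finite is dense and open, so its image in $X$ contains a dense open set $U$. A general $Z$ meets $U$. For $z\in Z\cap U$ choose a pencil $V$ in the family and a point $(z,t)\in V$ which is isolated in its fiber over $X$. All fibers of $V\to\PP^1$ have pure dimension $r$ and degree at most $a^r\gamma$. By Lemma \ref{lem_general}, each of them meets $Z$ in at most $\gamma D$ points. Hence any irreducible component of $V\cap(Z\times\PP^1)$ through $(z,t)$ is a curve of degree at most $\gamma D$ over $\PP^1$. Its image in $Z$ is a curve through $z$ of gonality at most $\gamma D$. This shows $\cg(Z)\le\gamma D$.

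For the lower bound, let $\mathcal C\to T$ be a covering family of smooth curves of gonality $\delta=\cg(Z)$ which map birationally onto their images in $Z$. For a general member we choose a map $u$ of degree $\delta$, and we apply Proposition \ref{pro_residual} with $\lambda=\gamma$ to get a pencil $V$. Hilbert schemes have only countably many components. After a dominant base change we may therefore assume that $T$ is smooth and that the maps $u$ and the pencils $V$ vary algebraically. We obtain a family of pencils
$$\mathcal V\subseteq T\times X\times\PP^1$$
together with a morphism $\mathcal C\to\mathcal V$.

Let $W$ be a general fiber of $\mathcal V\to T\times\PP^1$. Since $\delta>B$, the corresponding set $\Gamma_t$ contains a point $z$ at which $W$ is smooth and transversal to $Z$. By generic flatness $\mathcal V$ is smooth at this point. The image of the differential of $\mathcal V\to X$ contains $T_zW$. It also contains $T_zZ$, because $\mathcal C\to Z$ is generically smooth. So $\mathcal V$ dominates $X$, and $\ell(W)\ge\gamma$ by the definition of $\gamma$. Proposition \ref{pro_residual}(iii) now gives
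$$\cg(Z)\ge\gamma D-2B.$$

\section{Extending Maps to the Ambient Variety}
It remains to prove Theorem \ref{thm_extension} and the first formula of Theorem \ref{thm_main}. As for divisors in \cite{BCD14,LSU23}, the point is to show that exactly one of the varieties $W$ passes through a general point of $X$.

Let $f\colon Z\dashrightarrow\PP^n$ be dominant of degree $\delta\le\lambda D$, and let $m$ and $B$ be as in Section \ref{sec_residual}. On a resolution of $f$, the preimage of a general line is a smooth irreducible curve by Bertini's theorems. It is moving and birational onto its image in $Z$. Hence, for general $p\in\PP^n$, the set $f^{-1}(p)$ lies on a reduced subscheme $W_p\subseteq X$ of pure dimension $r$ with the properties (i)--(iii) of Proposition \ref{pro_residual}.

These properties determine $W_p$. Indeed, suppose that a component $W_0$ of $W_p$ is not contained in a second such subscheme $W_p'$. Then some form of degree $m$ vanishes on $W_p'$ but not on $W_0$. It cuts out on $W_0$ a set of dimension $r-1$ and of degree at most $m^2\le m'$, which contains more than $B$ points of $Z$. This contradicts Lemma \ref{lem_general}(i).

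The properties are constructible, so $p\mapsto W_p$ is a rational map from $\PP^n$ to the Chow variety of $X$. We resolve it by a birational morphism $T\to\PP^n$ with $T$ smooth and projective. Let $\mathcal W\subseteq T\times X$ be the closure of the union of the general $W_p$, and let
$$\pi\colon\mathcal W\to X$$
be the projection. Every fiber of $\mathcal W\to T$ lies in the support of an effective $r$-cycle of degree at most $m$. By Lemma \ref{lem_general}, the set $\pi^{-1}(Z)$ is therefore finite over $T$. In particular it has dimension $n$. One of its components is the closure $Z'$ of the graph of $f$.

Every irreducible component of $\mathcal W$ contains $Z'$ by property (i). For general $p$ there is a point $z\in f^{-1}(p)$ at which $W_p$ is smooth and transversal to $Z$. Then $\mathcal W$ is smooth of dimension $N$ at $(p,z)$, and the image of $d\pi$ contains $T_zW_p+T_zZ=T_zX$. We conclude that $\mathcal W$ is irreducible and that $\pi$ is \'etale at the generic point of $Z'$.

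Suppose that a second component $Z''$ of $\pi^{-1}(Z)$ dominates $Z$. Then $Z''$ has dimension $n$, so it is a finite cover of $T$. By property (ii) its degree over $T$ is at most $B$. Pulling back lines to $Z''$ and mapping them to $Z$, we get $\cg(Z)\le B$. For large $d_1$ this contradicts Corollary \ref{cor_bounded}(i).

Thus the fiber of $\pi$ over the generic point $\eta$ of $Z$ is a single reduced point, with the same residue field as $\eta$. Since $\pi$ is proper and dominant, Nakayama's lemma shows that it is an isomorphism over a neighborhood of $\eta$. The composition
$$\varphi\colon X\overset{\pi^{-1}}{\dashrightarrow}\mathcal W\to T\to\PP^n$$
is therefore defined at $\eta$ and restricts to $f$. The closure of its general fiber is $W_p$. By property (iii), this proves Theorem \ref{thm_extension} with $B_0=2B$.

Finally, fix a dominant map $X\dashrightarrow\PP^n$ whose general fiber $W$ satisfies $\ell(W)=\mu$. By Lemma \ref{lem_general}, its restriction to a general $Z$ is generically finite of degree at most $\mu D$. Hence $\irr(Z)\le\mu D$. Applying Theorem \ref{thm_extension} with $\lambda=\mu$ to a map of degree $\irr(Z)$, we obtain
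$$\irr(Z)\ge\mu D-B_0,$$
and Theorem \ref{thm_main} follows.

\end{document}
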